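\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\rk}{\mathrm k}\newcommand{\f}{\mathrm f}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\U}{\mathrm U}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\RH}{\mathrm H}\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Eis}{\mathrm{Eis}}\newcommand{\ep}{\mathrm{ep}}
\newcommand{\diag}{\mathrm{diag}}\newcommand{\CP}{\mathcal P}\newcommand{\CH}{\mathcal H}
\newcommand{\g}{\mathfrak g}\newcommand{\abs}[1]{\lvert#1\rvert}\newcommand{\sg}{{}^\sigma}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

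\begin{document}

\title[Quadratic twists of critical values]{Unitary periods and quadratic twists of critical Rankin--Selberg $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Galois equivariant relation, predicted by Deligne's conjecture, between a product of two consecutive critical values of a Rankin--Selberg $L$-function and any of its quadratic twists, for values to the right of the open critical strip. The number field and the two ranks are arbitrary, and no self-duality, interlacing or extra regularity is assumed. We deduce that the twists of such a value by Artin representations with $2$-group image are, up to algebraic factors, monomials in $r_1+1$ numbers, where $r_1$ is the number of real places.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}

Harder and Raghuram \cite{HR} and Raghuram \cite{Ra22} determined the rationality of the ratio of two consecutive critical values of a Rankin--Selberg $L$-function, for general linear groups of arbitrary ranks. Deligne's conjecture \cite{De} also predicts how a critical value changes under a twist of finite order (see Blasius \cite{Bl}). This article proves such a relation for quadratic twists, in all ranks and over every number field. It uses the tamely isobaric representations of Jin, Liu and Sun \cite{JLS}, with unitary periods in the place of Whittaker periods.

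\subsection{Critical points}

Let $\rk$ be a number field with ad\`ele ring $\A=\rk_\infty\times\A_\f$. For $i=1,2$, let $\Pi_i$ be a regular algebraic cuspidal automorphic representation of $\GL_{n_i}(\A)$, and put $n=n_1+n_2$. Let $\ep(\Pi_i)$ be the real number for which $\Pi_i\otimes\abs{\det}^{-\ep(\Pi_i)}$ is unitary. By \cite[Theorem 3.13]{Cl}, each $\sigma\in\Aut(\C)$ gives a regular algebraic cuspidal representation $\sg\Pi_i$, and $\Pi_i$ has finitely many such conjugates.

A point $s\in\frac n2+\Z$ is \emph{critical} if $L_\infty(s,\Pi_1\times\Pi_2^\vee)$ and $L_\infty(1-s,\Pi_1^\vee\times\Pi_2)$ are finite.

\begin{dfn}
A point $s_0$ is \emph{admissible} if $s_0$ and $s_0+1$ are critical and
\[
s_0+\ep(\Pi_1)-\ep(\Pi_2)\geq 1.
\]
\end{dfn}

An admissible point exists exactly when there are at least four consecutive critical points. If $\rk$ has a real place, this forces $n_1n_2$ to be even.

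For a Hecke character $\chi$ of finite order, let $L(s,\chi)$ be the finite part of the $L$-function of $\Pi_1\times\Pi_2^\vee\otimes\chi$, and set
\[
q(s,\chi):=\frac{L(s,\chi)}{L(s,1)}.
\]
Write $q_\sigma(s,\chi)$ for the same quotient formed with $\sg\Pi_1$ and $\sg\Pi_2$. If $s_0$ is admissible, these quotients are finite and nonzero at $s_0$ and $s_0+1$ (see Section \ref{secadm}).

\subsection{Twists of critical values}

\begin{thm}\label{main}
Let $s_0$ be admissible, let $\eta$ be a quadratic Hecke character of $\rk$, and let $\sigma\in\Aut(\C)$.

\noindent{\rm (a)} One has
\[
\sigma\bigl(q(s_0,\eta)\,q(s_0+1,\eta)\bigr)=q_\sigma(s_0,\eta)\,q_\sigma(s_0+1,\eta).
\]

\noindent{\rm (b)} If $\eta$ is trivial on $\rk_\infty^\times$, then $\sigma(q(s,\eta)^2)=q_\sigma(s,\eta)^2$ for $s\in\{s_0,s_0+1\}$. In particular, $q(s,\eta)$ is algebraic.
\end{thm}

For every real place $v$, fix a quadratic Hecke character $\eta^{(v)}$ that is nontrivial at $v$ and trivial at the other real places. For an Artin representation $\rho$ of $\rk$, let $d_v(\rho)$ be the dimension of the $(-1)$-eigenspace of a complex conjugation at $v$. Let $L^S(s,\rho)$ be the $L$-function of $\Pi_1\times\Pi_2^\vee\otimes\rho$ away from a finite set $S$ that contains the Archimedean and the ramified places.

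\begin{thm}\label{artin}
Let $s_0$ be admissible and $s\in\{s_0,s_0+1\}$. If the image of $\rho$ is a $2$-group, then
\[
L^S(s,\rho)\in\overline\Q^\times\cdot L(s,1)^{\dim\rho}\prod_{v\ \mathrm{real}}q(s,\eta^{(v)})^{d_v(\rho)}.
\]
\end{thm}

Relations of this kind were known when the $L$-value has a cohomological integral representation. Examples are balanced pairs with $n_2=n_1-1$ \cite{LLS} or $n_2=n_1$ \cite{JLLS}, and the conjugate self-dual situations surveyed in \cite{HL}. For general ranks, the closest result is the cross-ratio theorem of Chen \cite[Theorem 1.2]{Ch}; see also \cite{JY}. It applies to twists of every order, but it requires $\rk=\Q$ and a lower bound for all gaps in the infinity types of both representations. The only condition on the weights here is the existence of $s_0$. For instance, $\Pi_1$ may have trivial coefficient system and need not be self-dual. Applications of duality relations to ratios of critical values are given in \cite{CCDR}.

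These theorems fall short of the full conjecture. They do not treat twists of odd order or central values, they leave a sign undetermined in Theorem \ref{main}(b), and they do not identify any period with a motivic one.

\subsection{The method}

Let $\rk'/\rk$ be the extension attached to $\eta$. After suitable shifts, the isobaric sums of $(\Pi_1,\Pi_2)$ and of $(\Pi_1,\Pi_2\otimes\eta)$ have the same base change to $\rk'$, and this base change is cohomological. The period of its Eisenstein series over a unitary group is a sum of two Euler products, one for each of the two isobaric sums. We show that this period is a topological pairing. Two test vectors, differing at one unramified place, then express the ratio of the two Euler products through that pairing. Their common factor cancels, so we only need to know that it is nonzero. No auxiliary cusp form occurs, and hence no non-vanishing of central values is needed.

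The main input is the factorization of unitary periods, due to Jacquet \cite{Ja} and to Feigon, Lapid and Offen \cite{FLO}. The expression of Eisenstein periods as finite sums of Euler products comes from \cite{LR,Of,FLO}, and the unfolding by pseudo-Eisenstein series from \cite{JLR}. Proposition \ref{scat} is a variant of the constant term argument of \cite{HR}. The use of Cartan products in Section \ref{secarch} follows Sun \cite{Su}.

\section{Preliminaries}

\subsection{Admissible pairs}\label{secadm}

Let $\Sigma=(\Sigma_1,\Sigma_2)$ be a pair of cuspidal representations of $\GL_{n_1}(\A)$ and $\GL_{n_2}(\A)$. For $v\mid\infty$, the Langlands parameter of $\Sigma_{i,v}$ restricts on $\C^\times$ to a sum of characters $z^a\bar z^b$. Let $\gamma_v(\Sigma_i)$ be the multiset of the pairs $(a,b)$.

\begin{dfn}
The pair $\Sigma$ is \emph{admissible} if $\ep(\Sigma_1)-\ep(\Sigma_2)\geq1$ and, for each $v\mid\infty$, the multiset $\gamma_v:=\gamma_v(\Sigma_1)\cup\gamma_v(\Sigma_2)$ lies in $(\Z+\frac{n-1}2)^2$ and any two of its members satisfy
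\begin{equation}\label{incomp}
(a-a')(b-b')<0.
\end{equation}
\end{dfn}

\begin{lem}\label{dictionary}
A point $s_0\in\frac n2+\Z$ is admissible if and only if the pair
\begin{equation}\label{pair}
\Sigma=\bigl(\Pi_1\otimes\abs{\det}^{s_0+n_1/2},\ \Pi_2\otimes\abs{\det}^{n_1/2}\bigr)
\end{equation}
is admissible.
\end{lem}

\begin{proof}
The two conditions on exponents agree, so assume that they hold. The integrality condition is automatic. By purity \cite[Lemma 4.9]{Cl}, $a+b=2\ep(\Sigma_i)$ on $\gamma_v(\Sigma_i)$. Regularity then gives \eqref{incomp} within each $\gamma_v(\Sigma_i)$.

Let $(p,p')$ be the difference of a member of $\gamma_v(\Sigma_1)$ and a member of $\gamma_v(\Sigma_2)$, so that $p+p'\geq2$. If $v$ is real and $p=p'$, then $L_v(1-s,\Sigma_1^\vee\times\Sigma_2)$ has a factor $\Gamma_\R(1-s-p+e)$ with $e\in\{0,1\}$. This has a pole at $s=0$ or $s=1$. In all other cases the two $L$-factors have the factors $\Gamma_\C(s+\max(p,p'))$ and $\Gamma_\C(1-s-\min(p,p'))$. These are finite at both $s=0$ and $s=1$ if and only if $pp'<0$.
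\end{proof}

Let $\Sigma$ be admissible, and let $L(s,\Sigma,\chi)$ be the finite $L$-function of $\Sigma_1\times\Sigma_2^\vee\otimes\chi$. For the pair \eqref{pair} it equals $L(s+s_0,\chi)$. By \eqref{incomp}, $\Sigma_1$ is not of the form $\Sigma_2\otimes\chi\abs{\det}^t$ with $\chi$ of finite order and $t\in\R$. Hence, by \cite{JS,Sh},
\begin{equation}\label{nonzero}
\text{$L(s,\Sigma,\chi)$ and its Euler factors are finite and nonzero at $s=0,1$.}
\end{equation}
For the same reason $\Sigma_1\boxplus\Sigma_2$ is tamely isobaric in the sense of \cite[Definition 1.1]{JLS}. At a real place, $\gamma_v(\Sigma_i)$ is stable under $(a,b)\mapsto(b,a)$, and $\gamma_v$ has at most one member with $a=b$. So $n_1n_2$ is even if $\rk$ has a real place.

Let $P=MN$ be the standard parabolic subgroup of $G=\GL_n$ of type $(n_1,n_2)$. View $\Sigma$ as a representation of $M(\A)$, and form the normalized smooth induction
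\[
I(\Sigma)=\Ind_{P(\A)}^{G(\A)}\Sigma=I_\infty(\Sigma)\otimes I_\f(\Sigma).
\]
The representation $I_\infty(\Sigma)$ is irreducible and cohomological \cite[Propositions 2.3 and 2.4]{JLS}, and all local components of $I(\Sigma)$ are standard modules \cite[Theorem 4.1]{JLS}.

The representation $\delta_P^{1/2}\Sigma$ is regular algebraic. Put $\sg\Sigma:=\delta_P^{-1/2}\,\sg(\delta_P^{1/2}\Sigma)$. This pair is admissible by \cite[Proposition 4.10]{JLS}. In the situation of \eqref{pair}, it is the pair attached to $\sg\Pi_1$, $\sg\Pi_2$ and $s_0$. For $v\nmid\infty$, with residue cardinality $q_v$, we have (see \cite[Proposition 3.17]{Ra10})
\begin{equation}\label{euler}
\text{$\sigma$ maps $L_v(s,\Sigma,\chi)^{-1}\in\C[q_v^{-s}]$ to $L_v(s,\sg\Sigma,\sigma\circ\chi)^{-1}$.}
\end{equation}

Choose a $\sigma$-linear isomorphism between the finite parts of $\delta_P^{1/2}\Sigma$ and $\delta_P^{1/2}\,\sg\Sigma$. Applying it to the values of sections gives a $\sigma$-linear $G(\A_\f)$-isomorphism
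\[
t_\sigma:I_\f(\Sigma)\to I_\f(\sg\Sigma).
\]
It is a tensor product of local maps, each of which preserves supports.

\subsection{Eisenstein classes}\label{seceis}

Using the Iwasawa decomposition, extend $\diag(m_1,m_2)\mapsto\abs{\det m_1}$ to a function $m$ on $G(\A)$. For $\phi\in I(\Sigma)$, let $E(\phi,s)$ be the Eisenstein series of $\phi_s:=m^s\phi$. It is a meromorphic family of functions of uniform moderate growth, continuous in $\phi$ (see \cite{La}). It is holomorphic at $s=0$ by \cite[Proposition 4.2]{JLS}.

Let $K_\infty$ be a maximal compact subgroup of $G(\rk_\infty)$, and let $\g$ be the complexified Lie algebra of $G(\rk_\infty)$. For a parabolic subgroup $Q$ put
\[
Y_Q:=Q(\rk)\backslash G(\A)/K_\infty^0 .
\]
Let $F$ be an irreducible algebraic representation of $G(\rk\otimes_\Q\C)$. Write $\RH^i(Y_Q,F)$ for the limit of the groups $\RH^i(Y_Q/K_\f,F)$ over the open compact subgroups $K_\f$. A $\sigma$-linear $G(\rk)$-isomorphism from $F$ to its conjugate $\sg F$ induces $\sigma$-linear maps on cohomology, which we denote by $\sigma$.

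If $Q$ has Levi quotient $M_Q$ and nilpotent radical $\mathfrak n_Q$, then $\RH^i(Y_Q,F)$ is the unnormalized induction from $Q(\A_\f)$ to $G(\A_\f)$ of
\begin{equation}\label{kostant}
\bigoplus_j\RH^{i-j}\bigl(X_{M_Q},\RH^j(\mathfrak n_Q,F)\bigr).
\end{equation}
Here $X_{M_Q}$ is the locally symmetric space of $M_Q$. This description commutes with $\sigma$; see \cite[Chapter 4]{HR}.

Let $c$ be a cocycle in the $(\g,K_\infty^0)$-complex of $F\otimes I_\infty(\Sigma)$, and let $\phi\in I_\f(\Sigma)$. Applying $E(\,\cdot\,,0)$ to $c\otimes\phi$ gives a closed $F$-valued form $\Eis(c,\phi)$ on $Y_G$.

\begin{lem}\label{sigmaeis}
Given $c$ and $\sigma$, there is a cocycle $c'$ for $\sg F\otimes I_\infty(\sg\Sigma)$ such that
\[
\sigma[\Eis(c,\phi)]=[\Eis(c',t_\sigma\phi)]\qquad\text{for all }\phi\in I_\f(\Sigma).
\]
\end{lem}

\begin{proof}
By \cite[Theorem 18]{Fr}, $\RH^i(Y_G,F)$ is the $(\g,K^0_\infty)$-cohomology of the space of automorphic forms tensored with $F$. Let $\CH^i(\Sigma,F)$ be its summand with cuspidal support $\Sigma$. Cuspidal supports are determined by unramified Hecke eigenvalues \cite{JS}. So $\sigma$ maps $\CH^i(\Sigma,F)$ onto $\CH^i(\sg\Sigma,\sg F)$.

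Let $\mathfrak a=\R^2$ be the target of the logarithmic height map of $M$. By \cite[Theorem 4.5]{JLS}, the Eisenstein map identifies $\Ind(\C[\mathfrak a]\otimes\Sigma)$ with the space of automorphic forms of cuspidal support $\Sigma$. Its inverse is the $\Sigma$-component of the constant term along $P$.

Apply Delorme's lemma \cite[Theorem III.3.3]{BW} and the K\"unneth formula. The cohomology of $\mathfrak a$ with coefficients in $\C[\mathfrak a]$ is $\C$, in degree zero. It follows that the constant polynomials give all of $\CH^i(\Sigma,F)$, and that
\[
\CH^i(\Sigma,F)=W\otimes I_\f(\Sigma)
\]
for a quotient $W$ of $\RH^i(\g,K_\infty^0;F\otimes I_\infty(\Sigma))$. A standard module has only scalar endomorphisms, and hence so does $I_\f(\Sigma)$. Therefore $\sigma$ is the tensor product of $t_\sigma$ with a $\sigma$-linear map on $W$.
\end{proof}

Let $T$ be a finite set of places outside which $K_\f$ is maximal and $\Sigma$ is unramified. A subscript $\Sigma$ will denote the generalized eigenspace of the Hecke algebra outside $T$ for the eigenvalues of $I(\Sigma)$.

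\begin{lem}\label{threeblocks}
If $M_Q$ has at least three blocks, then $\RH^*(Y_Q/K_\f,F)_\Sigma=0$.
\end{lem}

\begin{proof}
By \eqref{kostant} and \cite[Theorem 18]{Fr}, each system of eigenvalues that occurs is that of an isobaric sum of at least three cuspidal representations. By \cite{JS} it differs from that of $\Sigma_1\boxplus\Sigma_2$.
\end{proof}

\section{Unitary periods of Eisenstein series}\label{secper}

In this section and the next, $\Sigma$ is an admissible pair over $\rk$, and $\rk'/\rk$ is a quadratic extension with character $\eta$. We assume that
\begin{equation}\label{noselftwist}
\Sigma_i\not\cong\Sigma_i\otimes\eta\qquad(i=1,2).
\end{equation}
The base change $\Sigma'=(\Sigma_1',\Sigma_2')$ is then cuspidal \cite{AC}, and it is an admissible pair over $\rk'$. We use the notation of Section \ref{seceis} for $\Sigma'$, and regard $G$, $P$, $M$, $N$ as groups over $\rk$ by restriction of scalars. Thus $G(\rk)=\GL_n(\rk')$.

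\subsection{Periods of cusp forms}

A nondegenerate Hermitian matrix $y$ is acted on by $y\cdot g=\bar g^{\,t}yg$, with stabilizer $\U(y)$. Unitary groups carry their Tamagawa measures. We use the following results of \cite[Theorems 0.1 and 10.2]{FLO}, for $i=1,2$. A twist by a power of $\abs{\det}$ reduces them to the unitary case.

\begin{itemize}
\item[(U1)] For each place $v$ of $\rk$ there are continuous functionals $\alpha_{i,v,y}$ on $\Sigma'_{i,v}$, indexed by the nondegenerate Hermitian matrices $y$ of size $n_i$ over $\rk_v$, with $\alpha_{i,v,y\cdot g}=\alpha_{i,v,y}\circ g$. For almost all $v$ they equal $1$ on a fixed spherical vector whenever $y$ is unimodular. For every rational $y$,
\[
\int_{\U(y)(\rk)\backslash\U(y)(\A)}\varphi(h)\,dh=\prod_v\alpha_{i,v,y}(\varphi_v),\qquad\varphi=\otimes_v\varphi_v\in\Sigma_i'.
\]
\item[(U2)] This period is nonzero on $\Sigma_i'$ if $\U(y)$ is quasi-split at every Archimedean place and at every finite place $v$ with $\Sigma_{i,v}\cong\Sigma_{i,v}\otimes\eta_v$.
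\end{itemize}

We also need a special case of the bound of Aizenbud and Lapid, proved in their appendix to \cite{FLO}.

\begin{itemize}
\item[(U3)] Let $\pi$ be an irreducible representation of $\GL_l(\C)$ induced from $l$ distinct characters of $\C^\times$. Suppose that complex conjugation permutes these characters with at most one fixed point. Then $\dim\Hom_{\U(p,p')}(\pi,\C)\leq1$, and this space is zero unless $\abs{p-p'}\leq1$.
\end{itemize}

Call an Archimedean place \emph{inert} if it does not split in $\rk'$. At an inert place, (U3) applies to $\Sigma'_{1,v}$, $\Sigma'_{2,v}$ and $I_v(\Sigma')$.

\begin{lem}\label{choicex}
There is a rational Hermitian matrix $x=\diag(x_1,x_2)$ of Witt index $r<n/2$ such that the $\U(x_i)$-period of $\Sigma'_i$ is nonzero for $i=1,2$, and $\U(x_1)$, $\U(x_2)$, $\U(x)$ are quasi-split at all Archimedean places.
\end{lem}

\begin{proof}
Start with forms $x_1,x_2$ whose unitary groups are quasi-split. Suppose that $x$ has Witt index $n/2$. By \eqref{noselftwist} and strong multiplicity one, there are two finite places with $\Sigma_{1,v}\not\cong\Sigma_{1,v}\otimes\eta_v$, and these do not split in $\rk'$. Replace $x_1$ by the form that differs from it exactly at these two places. Then $r<n/2$. In either case (U2) applies. Since $n_1n_2$ is even when $\rk$ has a real place, $\U(x)$ is quasi-split at infinity.
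\end{proof}

\subsection{Rapid decay}

Fix such an $x$ and put $H=\U(x)$. Choose mutually orthogonal hyperbolic pairs $(e_1,f_1),\dots,(e_r,f_r)$ in $V=\rk'^{\,n}$. Let $V_j$ be the span of $e_1,\dots,e_j$, and let $Q_j\subset G$ be the stabilizer of $V_j\subset V_j^\perp$. Since $r<n/2$, the Levi quotient of $Q_j$ has three blocks.

For $t>0$, let $a_j(t)\in H(\rk_\infty)$ act by $t$ on $e_1,\dots,e_j$, by $t^{-1}$ on $f_1,\dots,f_j$, and trivially on the orthogonal complement of these vectors. Put $a(t)=\prod_ja_j(t_j)$ for $t\in[1,\infty)^r$.

\begin{lem}\label{decay}
Let $\varphi$ be a function of uniform moderate growth on $G(\rk)\backslash G(\A)$ whose constant terms along $Q_1,\dots,Q_r$ vanish. For each compact set $\Omega\subset G(\A)$ and each $A>0$,
\[
\abs{\varphi(a(t)g)}\ll(\max_jt_j)^{-A}\qquad(g\in\Omega).
\]
The implied constant is bounded by a continuous seminorm of $\varphi$.
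\end{lem}

\begin{proof}
Choose $j$ with $t_j$ maximal. The points $a(t)g$ lie in a Siegel set, and their height is polynomial in $t_j$. All eigenvalues of $a(t)$ on $\mathfrak n_{Q_j}$ are at least $t_j$. The assertion therefore follows from the approximation of $\varphi$ by its constant term along $Q_j$ \cite[I.2.10--I.2.12]{MW}.
\end{proof}

A Siegel set of $H$ is contained in a set of points $a(t)g$ as above. The lemma applies to $E(\phi,s)$ and its derivatives. Hence the period
\[
\CP(\phi,s):=\int_{H(\rk)\backslash H(\A)}E(\phi,s)(h)\,dh
\]
converges. It is meromorphic in $s$ and holomorphic at $0$, and $\CP(\,\cdot\,,0)$ is a continuous $H(\A)$-invariant functional on $I(\Sigma')$.

\subsection{A sum of two Euler products}

Identify $P\backslash G$ with the Grassmannian of $n_1$-planes in $V$, by sending $g$ to the preimage under $g$ of the standard plane. Let $\Gr^\circ$ be the open subvariety of nondegenerate planes. It is a homogeneous space of $H$. For $g$ lying over $\Gr^\circ$ there is a unique pair $y(g)=(y_1,y_2)$ with
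\[
x\cdot g^{-1}\in\diag(y_1,y_2)\cdot N.
\]
An invariant gauge form defines measures $\mu_v$ on $\Gr^\circ(\rk_v)$. At almost all places we rescale them so that the integral points have volume $1$.

Put $\alpha_{v,y}=\alpha_{1,v,y_1}\otimes\alpha_{2,v,y_2}$. For $\kappa\in\{1,\eta\}$ and $\phi_v\in I_v(\Sigma')$, define the open period
\[
J_v^\kappa(\phi_v,s):=\int_{\Gr^\circ(\rk_v)}\kappa_v(\det y_1)\,\abs{\det y_1}_v^{s+\frac{n_2}2}\abs{\det y_2}_v^{-\frac{n_1}2}\,\alpha_{v,y(g)}(\phi_{v,s}(g))\,d\mu_v(g).
\]
The integrand is left $P(\rk_v)$-invariant.

At an unramified nonsplit place, the values of the functionals $\alpha_{i,v,y}$ on the spherical vector form Hironaka's spherical function \cite{Hi}. At a split place they form the zonal spherical function. The explicit formulas give the following (see \cite{Of} and \cite[Sections 4 and 7]{FLO}). To match the normalization there, we multiply all $\alpha_{1,v,y}$ by $\eta_v(\det y)$ if necessary. This does not affect (U1).

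\begin{itemize}
\item[(U4)] For almost all $v$, the normalized spherical section $\phi_v^\circ$ satisfies
\[
J_v^\kappa(\phi_v^\circ,s)=R_{\kappa,v}(s):=\frac{L_v(s,\Sigma,\kappa\eta)}{L_v(s+1,\Sigma,\kappa)}.
\]
Moreover $\abs{\alpha_{v,y}(\phi_v^\circ(1))}\leq\|y\|_v^C$ with $C$ independent of $v$, where $\|y\|_v$ is the largest absolute value of an entry of $y$ or $y^{-1}$.
\end{itemize}

Let $S$ be a finite set of places, containing the Archimedean places and at least one finite place. We take it so large that outside $S$ all data are unramified, $x$ is unimodular, and the statements above for almost all $v$ hold.

\begin{prp}\label{unfold}
Let $\phi=\otimes_v\phi_v\in I(\Sigma')$. Suppose that for every finite $v$, either $v\notin S$ and $\phi_v=\phi_v^\circ$, or $\phi_v$ is supported on a compact subset of $\Gr^\circ(\rk_v)$. Then for $\mathrm{Re}(s)\gg0$,
\[
\CP(\phi,s)=C_0\Bigl(\prod_vJ_v^1(\phi_v,s)+\prod_vJ_v^\eta(\phi_v,s)\Bigr),
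\]
where $C_0>0$ depends only on the measures.
\end{prp}

\begin{proof}
We first check that the integral over $\Gr^\circ(\A)$ of the product of the local integrands converges absolutely. Represent points by elements $g$ of the standard maximal compact subgroup. Then $\|y(g)\|_v$ and the density of $\mu_v$ are bounded by powers of $\abs{\det y_1}_v^{-1}$, up to constants that are uniform for $v\notin S$. At an Archimedean place, convergence for large $\mathrm{Re}(s)$ follows from the moderate growth of $\Sigma'_v$. At a spherical place, (U4) bounds the absolute integral by $1+O(q_v^{C'-\mathrm{Re}(s)})$, uniformly in $v$. At the remaining places the support is compact.

For $f\in C_c^\infty(\R_{>0})$, let
\[
\theta_f(g)=\sum_{\gamma\in P(\rk)\backslash G(\rk)}f(m(\gamma g))\,\phi(\gamma g)(1).
\]
The sum of the absolute values is bounded on $H(\A)$; see \cite[II.1.10]{MW} and its proof. So the integral of $\theta_f$ over $H(\rk)\backslash H(\A)$ unfolds into a sum over the $H(\rk)$-orbits of $n_1$-planes $W\subset V$.

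Suppose that $R=W\cap W^\perp$ is nonzero. Let $N_R$ be the unipotent radical of the stabilizer of $R$ in $H$. It is a normal subgroup of the stabilizer of $W$. Since $R^\perp/R=W/R\oplus W^\perp/R$, the image of $N_R$ in $\GL(W)\times\GL(V/W)$ is
\[
\Hom(W/R,R)\times\Hom(V/R^\perp,R^\perp/W).
\]
This is the unipotent radical of a parabolic subgroup. It is nontrivial, because $r<n/2$ excludes $W=W^\perp$. By cuspidality of $\Sigma'$, the orbit of $W$ contributes zero.

If $W$ is nondegenerate, its stabilizer is $\U(y_1)\times\U(y_2)$, and the inner integral is given by (U1). The remaining integral is over the $H(\A)$-orbit of $W$ in $\Gr^\circ(\A)$. Since we use Tamagawa measures, it is taken with respect to a multiple of $\prod_v\mu_v$ that is independent of $W$.

By Witt's theorem, local and global orbits are classified by the classes of $y_1$ and $y_2$. By Landherr's classification of Hermitian forms, an $H(\A)$-orbit contains a rational point if and only if $\eta(\det y_1)=1$, and it then contains exactly one $H(\rk)$-orbit. The sum over nondegenerate orbits is therefore the integral over $\Gr^\circ(\A)$ with the weight $\frac12(1+\eta(\det y_1))$.

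Finally write $f(u)=\int_{\mathrm{Re}(s)=s_1}\hat f(s)u^s\,ds$ with $s_1\gg0$. By Lemma \ref{decay} and the first paragraph, we may interchange the integrations, and both sides of the asserted formula have polynomial growth on this line. We have shown that they have the same integral against every $\hat f$. Hence they are equal.
\end{proof}

\subsection{Two test vectors}\label{sectest}

Let $w\notin S$ be a nonsplit place. For $j\geq0$, let $\phi_w^{(j)}$ be the section whose restriction to the maximal compact subgroup equals $\phi_w^\circ$ where $\det y_1$ has valuation $j$, and is zero elsewhere. Expand
\[
R_{1,w}(s)=\sum_{j\geq0}b_jq_w^{-js},\qquad b_0=1.
\]
On the set where $\det y_1$ has valuation $j$, the integrand of $J_w^\kappa$ depends on $s$ only through $q_w^{-js}$, and $\eta_w(\det y_1)=(-1)^j$. So (U4) gives
\[
J_w^1(\phi_w^{(j)},s)=b_jq_w^{-js},\qquad J_w^\eta(\phi_w^{(j)},s)=(-1)^jb_jq_w^{-js}.
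\]

For each finite $v\in S$, let $\phi_v$ be supported on a compact subset of the $H(\rk_v)$-orbit of the standard plane. Put $T=S\cup\{w\}$ and
\begin{equation}\label{testvec}
\phi^{(j)}:=\bigotimes_{v\in S,\ v\nmid\infty}\phi_v\ \otimes\ \phi_w^{(j)}\ \otimes\ \bigotimes_{v\notin T}\phi_v^\circ\ \in I_\f(\Sigma').
\end{equation}
Let $R_\kappa^T(s)$ be the meromorphic continuation of $\prod_{v\notin T}R_{\kappa,v}(s)$. By \eqref{nonzero}, the number $R_\kappa:=R^T_\kappa(0)$ is finite and nonzero.

\begin{prp}\label{relation}
Let $j$ be odd, with $b_j\neq0$.

\noindent{\rm (a)} For all $\phi_\infty\in I_\infty(\Sigma')$,
\[
(R_1+R_\eta)\,\CP(\phi_\infty\otimes\phi^{(j)},0)=b_j\,(R_1-R_\eta)\,\CP(\phi_\infty\otimes\phi^{(0)},0).
\]

\noindent{\rm (b)} For a suitable choice of the $\phi_v$ with $v\in S$, one of these two periods is nonzero.
\end{prp}

\begin{proof}
By continuity we may assume that $\phi_\infty$ is a pure tensor. Let $v$ be an inert Archimedean place. By (U3), $\alpha_{v,y}$ vanishes unless both $\U(y_i)$ are quasi-split. One of the $n_i$ is even, so this forces $y_i\cong x_i$ for both $i$.

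Consequently, for every $v\in S$ we have $\eta_v(\det y_1)=\eta_v(\det x_1)$ wherever the integrand of $J_v^\kappa$ is nonzero. The product of these signs over $S$ is $1$. Put $J_S(s)=C_0\prod_{v\in S}J_v^1(\phi_v,s)$. Proposition \ref{unfold} gives, for $\mathrm{Re}(s)\gg0$,
\begin{align*}
\CP(\phi_\infty\otimes\phi^{(0)},s)&=J_S(s)\bigl(R^T_1(s)+R^T_\eta(s)\bigr),\\
\CP(\phi_\infty\otimes\phi^{(j)},s)&=b_jq_w^{-js}J_S(s)\bigl(R^T_1(s)-R^T_\eta(s)\bigr).
\end{align*}
Eliminating $J_S$ and continuing to $s=0$ proves (a).

By Lemma \ref{choicex}, $\alpha_{v,(x_1,x_2)}\neq0$ for all $v$. So we can choose each $\phi_v$, $v\in S$, supported near the standard plane and such that $J_v^1(\phi_v,0)\neq0$. Then $J_S$ is entire and $J_S(0)\neq0$. The numbers $R_1\pm R_\eta$ are not both zero, and (b) follows.
\end{proof}

Part (a) does not use the non-vanishing in Lemma \ref{choicex}. It therefore holds for $\sg\Sigma$ with the same $x$, once $S$ is large enough for $\sg\Sigma$ as well.

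\section{$\Aut(\C)$-action on the unitary periods}

\subsection{Unitary cycles}

Choose $K_\infty$ so that its Cartan involution preserves $H(\rk_\infty)$, and put $K_H=K_\infty\cap H(\rk_\infty)$. For a neat open compact subgroup $K_\f$ of $G(\A_\f)$, let
\[
X_H:=H(\rk)\backslash H(\A)/K_H^0\,(K_\f\cap H(\A_\f)),\qquad d:=\dim X_H.
\]
Orient $X_H$ by a generator $\mathfrak o$ of $\wedge^d(\mathrm{Lie}\,H(\rk_\infty)/\mathrm{Lie}\,K_H)$.

Let $F$ be the coefficient system of $I_\infty(\Sigma')$, and let $\ell$ be an $H(\rk\otimes_\Q\C)$-invariant functional on $F$. Its conjugate $\sg\ell$ on $\sg F$ is $H(\rk)$-invariant, hence $H(\rk\otimes_\Q\C)$-invariant by Zariski density. For a cocycle $c$ of degree $d$ and $\phi\in I_\f(\Sigma')^{K_\f}$, we have
\begin{equation}\label{cycleint}
\int_{X_H}\ell(\Eis(c,\phi))=C_1\,\CP\bigl((\ell\otimes1)(c(\mathfrak o))\otimes\phi,\,0\bigr),
\end{equation}
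where $C_1>0$ depends only on $K_\f$, $\mathfrak o$ and the measure.

\begin{prp}\label{rational}
With $c'$ as in Lemma \ref{sigmaeis},
\[
\sigma\Bigl(\int_{X_H}\ell(\Eis(c,\phi))\Bigr)=\int_{X_H}\sg\ell(\Eis(c',t_\sigma\phi)).
\]
\end{prp}

\begin{proof}
Since $X_H$ need not be compact, we express the integral as a pairing in relative cohomology.

For $D\subset\{1,\dots,r\}$, put $Q_D=\bigcap_{j\in D}Q_j$ and $Y_D=Y_{Q_D}/K_\f$, with $Q_\emptyset=G$. There are covering maps $Y_D\to Y_{D\setminus\{j\}}$. Let $C_D$ be the oriented cone $[1,\infty)^D$, whose boundary is a signed sum of the cones $C_{D\setminus\{j\}}$. Using smooth singular chains, form the complex
\[
\mathcal C_*:=\bigoplus_DC_D\otimes\mathrm{Ch}_*(Y_D,F^\vee),
\]
with the boundary operator of a product, followed by the covering maps. Let $\mathcal C^*$ be its dual. Restriction to the term $D=\emptyset$ is Hecke equivariant and commutes with $\sigma$. By Lemma \ref{threeblocks} it induces an isomorphism
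\begin{equation}\label{edge}
\RH^*(\mathcal C^*)_{\Sigma'}\xrightarrow{\ \sim\ }\RH^*(Y_\emptyset,F)_{\Sigma'}.
\end{equation}

The geodesic action \cite[Section 3]{BS} of the elements $a_j(t)$, $j\in D$, commutes with the left action of $Q_D(\rk)$ and the right action of $G(\A_\f)$. It gives maps $\pi_D:C_D\times Y_D\to Y_\emptyset$ that agree along the faces of the cones. For $\omega=\Eis(c,\phi)$ define a cochain
\[
\beta_\omega(C_D\otimes z):=\int_{C_D\times z}\pi_D^*\omega .
\]
By Lemma \ref{decay}, the integral converges and Stokes' formula has no term at infinity. Thus $\beta_\omega$ is a cocycle. It is a Hecke eigenvector, and it restricts to $\omega$. So its class is the preimage of $[\omega]$ under \eqref{edge}. The same applies to $\omega'=\Eis(c',t_\sigma\phi)$. Lemma \ref{sigmaeis} now gives
\[
\sigma[\beta_\omega]=[\beta_{\omega'}].
\]

The groups $Q_D\cap H$ are the standard parabolic subgroups of $H$. By Saper's tiling theorem \cite[Section 5]{Sa}, $X_H$ contains a compact manifold with corners $Z_\emptyset$ with the following property. The union $Z_D$ of its closed faces of type $D$ lifts to the covering of $X_H$ attached to $Q_D\cap H$, and the geodesic cones $C_D\times Z_D$ tile $X_H$. Orient the tiles compatibly with $X_H$, and map $Z_D$ to $Y_D$. The boundaries of the tiles cancel, so
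\[
Z(\ell):=\sum_DC_D\otimes(Z_D\otimes\ell)
\]
is a cycle in $\mathcal C_d$. The geodesic actions for $H$ and $G$ are compatible, and therefore
\[
\int_{X_H}\ell(\omega)=\langle[\beta_\omega],Z(\ell)\rangle .
\]
The chains $Z_D$ are finite and integral. Hence $\sigma$ maps this pairing to $\langle[\beta_{\omega'}],Z(\sg\ell)\rangle$.
\end{proof}

The following Archimedean statement is proved in Section \ref{secarch}.

\begin{thm}\label{arch}
Let $\lambda$ be a nonzero continuous $H(\rk_\infty)$-invariant functional on $I_\infty(\Sigma')$. There are an invariant functional $\ell$ on $F$ and a cocycle $c$ of degree $d$ such that $(\ell\otimes\lambda)(c(\mathfrak o))\neq0$.
\end{thm}

\subsection{Proof of Theorem \ref{main}(a)}

Let $\Sigma$ be the pair \eqref{pair}, and fix $\sigma$. If \eqref{noselftwist} fails, it also fails for $\sg\Sigma$, and both sides of the identity equal $1$. So assume \eqref{noselftwist}. Base change commutes with $\sigma$, as one sees on Satake parameters. Take $S$ large enough for both $\Sigma$ and $\sg\Sigma$.

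Note that $R_{1,v}(s)/R_{\eta,v}(s)$ is the Euler factor at $v$ of
\[
q(s_0+s,\eta)\,q(s_0+s+1,\eta).
\]
By \eqref{nonzero} and \eqref{euler}, we may discard finitely many of these factors. If they equal $1$ identically in $s$ for all $v\notin S$, the same holds for $\sg\Sigma$ and we are done.

Otherwise choose $w\notin S$ with $R_{1,w}\neq R_{\eta,w}$. Then $w$ is nonsplit, and $R_{\eta,w}$ is obtained from $R_{1,w}$ by changing the sign of $q_w^{-s}$. Hence $b_j\neq0$ for some odd $j$.

Choose the data as in Proposition \ref{relation}(b). One of the functionals $\CP(\,\cdot\otimes\phi^{(0)},0)$ and $\CP(\,\cdot\otimes\phi^{(j)},0)$ on $I_\infty(\Sigma')$ is nonzero. Let $\ell$ and $c$ be given by Theorem \ref{arch} for this functional. Choose a neat $K_\f$ that fixes both vectors, and put
\[
p_i:=\int_{X_H}\ell(\Eis(c,\phi^{(i)}))\qquad(i=0,j).
\]
By \eqref{cycleint} and Proposition \ref{relation}(a),
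\[
(p_0,p_j)\neq(0,0)\qquad\text{and}\qquad(b_jp_0-p_j)R_1=(b_jp_0+p_j)R_\eta.
\]
Since $R_1$, $R_\eta$ and $b_j$ are nonzero, neither bracket vanishes, and
\begin{equation}\label{final}
\frac{R_1}{R_\eta}=\frac{b_jp_0+p_j}{b_jp_0-p_j}.
\end{equation}

The vectors $t_\sigma\phi^{(0)}$ and $t_\sigma\phi^{(j)}$ are of the form \eqref{testvec} for $\sg\Sigma$, with common components at $S$. By \eqref{euler}, the coefficient $b_j$ is replaced by $\sigma(b_j)$. By Proposition \ref{rational}, the integrals formed with $c'$ and $\sg\ell$ are $\sigma(p_0)$ and $\sigma(p_j)$. Proposition \ref{relation}(a) for $\sg\Sigma$ now shows that its quotient $R_1/R_\eta$ is the image of \eqref{final} under $\sigma$. This proves Theorem \ref{main}(a). \qed

\section{Individual critical values}

In this section $G=\GL_n$ over $\rk$ again.

\subsection{Constant terms}

\begin{prp}\label{scat}
Let $s_0$ be admissible, and let $\chi$ be a Hecke character of finite order that is trivial on $\rk_\infty^\times$. Then
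\[
\sigma\Bigl(\frac{q(s_0,\chi)}{q(s_0+1,\chi)}\Bigr)=\frac{q_\sigma(s_0,\sigma\circ\chi)}{q_\sigma(s_0+1,\sigma\circ\chi)}.
\]
\end{prp}

\begin{proof}
Let $\Sigma$ be the pair \eqref{pair}, with coefficient system $F$, and put $\Sigma_\chi=(\Sigma_1\otimes\chi,\Sigma_2)$. Let $S$ contain the Archimedean and the ramified places, and set
\[
R(\Sigma):=L^S(0,\Sigma,1)/L^S(1,\Sigma,1).
\]

Let $P^-=MN^-$ be opposite to $P$. For $Q\in\{P,P^-\}$, let $r_Q$ be the pullback from $\CH^*(\Sigma,F)$ to $\RH^*(Y_Q,F)$, followed by the projection to the summand of \eqref{kostant} that belongs to $\delta_Q^{1/2}\Sigma$. This summand is $W_Q\otimes(\delta_Q^{1/2}\Sigma)_\f$, where $W_Q$ depends only on $\Sigma_\infty$. Both maps commute with $\sigma$. By the proof of Lemma \ref{sigmaeis}, $r_P$ is bijective, and $W_Q$ is a quotient of the cohomology of $F\otimes\Ind_Q^G\Sigma_\infty$.

For a cocycle $c$, let $\bar c$ be its class in $W_P$. Let $c^-\in W_{P^-}$ be the class of its image under the Archimedean intertwining integral over $N^-$. This integral converges, and it is an isomorphism because $I_\infty(\Sigma)$ is irreducible. So we can choose $c$ with $c^-\neq0$. Choose a nonzero pure tensor $u\in\Sigma_\f$ that is spherical outside $S$, and put
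\[
z=\bar c\otimes u,\qquad z^-=c^-\otimes u.
\]

For each finite $v\in S$, fix an open compact subgroup $U_v$ of $N^-(\rk_v)$. Let $e(z)\in\CH^*(\Sigma,F)$ be the class for which the section $r_P(e(z))$ is spherical outside $S$, is supported on $P(\rk_v)U_v$ at the finite places of $S$, and has the value $z$ on $\prod_vU_v$. The constant term formula and the Gindikin--Karpelevich formula give
\begin{equation}\label{gk}
r_{P^-}(e(z))(1)=C_2\,R(\Sigma)\,z^-,
\end{equation}
where $C_2>0$ depends only on the measures and the $U_v$.

Write $\sigma(z)=z'=\bar c'\otimes u'$, and put $z'^-=c'^-\otimes u'$. The function $\chi(\det m_1)$ is locally constant on $X_M$. Multiplication by it carries the summands for $\Sigma$ to those for $\Sigma_\chi$, without changing the Archimedean data. By the definition of $e$,
\[
\sigma(e(\chi z))=e((\sigma\circ\chi)z').
\]
Apply \eqref{gk} to both sides and cancel the function $\sigma\circ\chi$. This gives
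\[
\sigma(R(\Sigma_\chi))\cdot\sigma(C_2z^-)=R(\sg(\Sigma_\chi))\cdot C_2z'^- .
\]
The same identity holds for the trivial character, and $z^-\neq0$. Dividing the two identities and using \eqref{euler} proves the proposition.
\end{proof}

Multiplying and dividing the identity of Theorem \ref{main}(a) by that of Proposition \ref{scat} gives the identities in Theorem \ref{main}(b). The number $q(s,\eta)^2$ then has finitely many conjugates under $\Aut(\C)$, so it is algebraic.

\subsection{Proof of Theorem \ref{artin}}

Let $\Gamma$ be a finite Galois group over $\rk$, of $2$-power order, through which $\rho$ and all the $\eta^{(v)}$ factor. We may enlarge $S$ to contain its ramified places.

The fixed field $\rk_C$ of a subgroup $C\subset\Gamma$ is reached from $\rk$ by quadratic steps. By \cite{AC}, the base change of $\Sigma_i$ to $\rk_C$ is an isobaric sum of cuspidal representations with the exponent $\ep(\Sigma_i)$. Take one summand for each $i$, and twist the first by a character $\chi$ of $C$. After a common half-integral shift this is an admissible pair, because \eqref{incomp} passes to subsets. The $L$-function twisted by $\Ind_C^\Gamma\chi$ is the product of the $L$-functions of these pairs.

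Irreducible representations of a $2$-group are monomial. So, by \eqref{nonzero}, the twisted $L$-functions are finite and nonzero at $s$. They define a homomorphism
\[
\Lambda:\{\text{virtual characters of }\Gamma\}\to\C^\times/\overline\Q^\times,\qquad\tau\mapsto L^S(s,\tau).
\]
The target is a $\Q$-vector space. Tensoring it with $\C$, we extend $\Lambda$ linearly to all class functions.

Let $g\in\Gamma$ be neither the identity nor a complex conjugation at a real place of $\rk$. Let $C=\langle g\rangle$, and let $\xi$ be the character of order two of $C$. It equals $-1$ exactly on the generators of $C$, and none of these is a complex conjugation. So $\xi$ is a quadratic character of $\rk_C$ that is trivial at infinity. Theorem \ref{main}(b) over $\rk_C$ gives
\[
\Lambda\bigl(\Ind_C^\Gamma(\chi-\chi\xi)\bigr)=0\qquad\text{for all characters $\chi$ of $C$}.
\]
The functions $\chi-\chi\xi$ span the functions on $C$ supported on its generators. Hence $\Lambda$ kills the characteristic function of the conjugacy class of $g$.

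Thus $\Lambda$ kills every class function that vanishes at the identity and at all complex conjugations. The character of
\[
\rho-(\dim\rho)\cdot1-\sum_{v\ \mathrm{real}}d_v(\rho)\,(\eta^{(v)}-1)
\]
has this property, and the theorem follows. \qed

\section{Proof of Theorem \ref{arch}}\label{secarch}

We return to the notation of Section \ref{secper}. At each Archimedean place, $I_v(\Sigma')$ has at most one $H(\rk_v)$-invariant functional up to scalars. This is Schur's lemma at a split place and (U3) at an inert place. So $\lambda=\otimes_v\lambda_v$ with $\lambda_v\neq0$. By the K\"unneth formula it suffices to treat one place, and we drop $v$ from the notation.

\subsection{Split places}

After an automorphism of the second factor, $H$ is the diagonal subgroup of $\GL_n(\rk_v)\times\GL_n(\rk_v)$. The functional $\lambda$ identifies $I(\Sigma')$ with $\pi\widehat\otimes\pi^\vee$ for an irreducible cohomological representation $\pi$. Then $F=F_\pi\otimes F_\pi^\vee$, where $F_\pi$ is the coefficient system of $\pi$. Let $\ell$ be the natural pairing.

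If $c_1$ and $c_2$ are cocycles of complementary degrees for $F_\pi\otimes\pi$ and $F_\pi^\vee\otimes\pi^\vee$, then $(\ell\otimes\lambda)((c_1\otimes c_2)(\mathfrak o))$ is their cup product. It is nonzero for some $c_1$ and $c_2$, by Poincar\'e duality for relative Lie algebra cohomology \cite[Chapter I]{BW}.

\subsection{Inert places: the invariant functionals}

Here $G=\GL_n(\C)$. After conjugation, $K=\U(n)$ and $H=\U(w_0)$, where $w_0$ is the antidiagonal permutation matrix. Then $K_H$ is the centralizer of $w_0$ in $K$, and it is connected. Let $B$ be the upper triangular Borel subgroup, $T_c$ the diagonal torus of $K$, and $\varrho$ the half sum of the positive roots of $K$.

Write $\gamma_v=\{(a_i,b_i)\}$ with $a_1>\dots>a_n$. Then $b_i=a_{n+1-i}$, and $I:=I(\Sigma')$ is induced from the character $\psi(t)=\prod_it_i^{a_i}\bar t_i^{\,b_i}$ of $B$. Put
\[
\mu=(a_1,\dots,a_n)-\varrho,\qquad\nu=\mu-w_0\mu .
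\]
Then $\psi|_{T_c}=2\varrho+\nu$.

Let $V_\tau$ denote the irreducible representation of $K$ with highest weight $\tau$. Suppose that $w_0\tau=-\tau$. Then $V_\tau$ has a nondegenerate invariant bilinear form $\langle\,,\rangle$. By the Cartan--Helgason theorem \cite[Chapter V, Theorem 4.1]{He}, its $K_H$-fixed vectors form a line $\C e_\tau$, and $e_\tau$ has a nonzero highest weight component.

The character $\psi$ is trivial on the minimal parabolic subgroup $B\cap H$ of $H$, and $\delta_B^{1/2}$ restricts to $\delta_{B\cap H}$. Hence $f\mapsto\int_{K_H}f(k)\,dk$ is an $H$-invariant functional on $I$. The minimal $K$-type $V_{2\varrho+\nu}$ embeds in $I$ by sending $u$ to the function whose value at $k$ is the highest weight component of $ku$. So this functional is nonzero on $e_{2\varrho+\nu}$. By uniqueness we may take it to be $\lambda$.

The coefficient system is $F=V_\mu^\vee\otimes V_\mu$, with $g$ acting through $(g,\bar g^{-t})$. The functional
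\[
\ell(u^\vee\otimes u):=u^\vee(w_0u)
\]
is $H$-invariant. It is nonzero on the vector of lowest $T_c$-weight $-\nu$, and hence on the $K$-type $V_\nu\subset F$ that this vector generates.

\subsection{Inert places: the cocycle}

Identify the complexified tangent space $\mathfrak p$ of $G/K$ with $\mathfrak{gl}_n(\C)$. By Frobenius reciprocity, the cochain complex is
\[
\Hom_K(\wedge^*\mathfrak p,F\otimes I)=\Hom_{T_c}(\wedge^*\mathfrak p,F\otimes\psi).
\]
All weights of $\wedge^*\mathfrak p$ are at most $2\varrho$, and $2\varrho$ has multiplicity $2^n$. All weights of $F\otimes\psi$ are at least $2\varrho$, and $2\varrho$ has multiplicity one. So the complex has total dimension $2^n$. By Delorme's lemma its cohomology has the same dimension. Therefore every cochain is a cocycle.

The complexified tangent space of $H/K_H$ is the $(-1)$-eigenspace of $\mathrm{Ad}(w_0)$ on $\mathfrak p$. It has a basis consisting of the matrices $E_{i,j}-E_{n+1-i,n+1-j}$ with $i<j$, together with some diagonal matrices. Thus $\mathfrak o$ has a nonzero component of weight $2\varrho$. Since $\mathfrak o$ is $K_H$-fixed, there is a $K$-homomorphism $\wedge^d\mathfrak p\to V_{2\varrho}$ that sends $\mathfrak o$ to $e_{2\varrho}$.

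The Cartan product $V_{2\varrho}\otimes V_\nu\to V_{2\varrho+\nu}$ and the self-duality of $V_\nu$ give a $K$-homomorphism
\[
V_{2\varrho}\to V_\nu\otimes V_{2\varrho+\nu}\subset F\otimes I.
\]
Let $c$ be the composite of these two homomorphisms. The restrictions of $\ell$ and $\lambda$ to the two $K$-types are nonzero multiples of $\langle e_\nu,\cdot\,\rangle$ and $\langle e_{2\varrho+\nu},\cdot\,\rangle$. So $(\ell\otimes\lambda)(c(\mathfrak o))$ is a nonzero multiple of
\[
\langle e_{2\varrho}\cdot e_\nu,\ e_{2\varrho+\nu}\rangle .
\]
By the Borel--Weil theorem, a Cartan product of nonzero vectors is nonzero. The vector $e_{2\varrho}\cdot e_\nu$ is $K_H$-fixed, so it is a nonzero multiple of $e_{2\varrho+\nu}$. The invariant form is nondegenerate on the $K_H$-fixed line, and the displayed number is therefore nonzero. This proves Theorem \ref{arch}. \qed

\end{document}
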